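\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\usepackage[noend,ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Eval}{\textsf{eval}}
\newcommand{\Pivot}{\textsf{pivot}}
\newcommand{\eps}{\varepsilon}

\title{Strongly Polynomial Shortest Paths in Weighted Regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weighted region problem asks for a cheapest path through a planar subdivision in which every face has its own price per unit of length. For Euclidean lengths, many approximation schemes are known. Their running times depend on the numbers in the input, that is, on coordinates, angles, or the ratio of the weights. For $L_1$ lengths, exact algorithms are known in special cases such as axis-parallel subdivisions.

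We give algorithms for arbitrary subdivisions with $n$ triangles whose running times are independent of both the geometry and the weights. For $L_1$, $L_\infty$, and every other polygonal norm, we compute an exact shortest path with polynomially many arithmetic operations. For the Euclidean norm, we compute a $(1+\eps)$-approximation with $n^{O(1)}\log(2/\eps)$ operations.
\end{abstract}

\section{Introduction}

Moving through water, sand, or forest costs different amounts per meter. The \emph{weighted region problem} of Mitchell and Papadimitriou~\cite{MP91} is the standard model for this situation: each face of a planar subdivision has a weight, and a path pays its length in each face times the weight of that face. The problem arises in route planning and geographic information systems, and it is a close relative of continuous similarity measures for curves~\cite{BNW22}.

For Euclidean lengths, the optimum cannot in general be computed with arithmetic operations and roots~\cite{DGMOS14}. Research has therefore concentrated on $(1+\eps)$-approximations. We recall the main approaches (see also Table~\ref{tab:algs}).

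\begin{itemize}
\item Wavefront propagation~\cite{MP91}: The algorithm traces rays that refract according to Snell's law and aims them by numerical search. Its running time is logarithmic in $1/\eps$, but it grows with the coordinates and the weights.
\item Steiner points~\cite{AMS05,SR06}: These algorithms search a graph on sample points. The dependence on $n$ is almost linear, and Sun and Reif~\cite{SR06} avoid any dependence on the weights. The number of samples grows without bound when triangles become thin.
\item Geometry-independent sampling~\cite{CNVW08,CJV15}: Cheng et al.~\cite{CNVW08} remove the geometric parameters at the price of a factor polynomial in the weight ratio~$\rho$. Cheng, Jin, and Vigneron~\cite{CJV15} reduce this factor to $\log^2\rho$. Both running times are polynomial in $1/\eps$.
\end{itemize}

None of these running times is bounded by a function of $n$ and $\eps$. The obstacle is a thin and heavy triangle. A segment crossing it can be translated at little cost, but rounding its two endpoints independently can be arbitrarily expensive. This leaves the question whether the problem has a \emph{strongly polynomial} approximation scheme, that is, one whose number of operations does not depend on the input numbers.

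Exact algorithms exist for the weights $0$, $1$, $\infty$~\cite{GMMN90} and for $L_1$ lengths in axis-parallel subdivisions~\cite{CKT00}. Cheng and Jin~\cite{CJ14b} compute exact shortest paths for polyhedral distance functions on unweighted surfaces. We are not aware of an exact polynomial-time algorithm for $L_1$ lengths in general weighted subdivisions.

\begin{table}[t]
\centering
\caption{Approximation schemes for Euclidean lengths. $\Delta$: largest integer coordinate, $\rho$: ratio of the largest to the smallest weight, $C,C'$: factors depending on the instance.}\label{tab:algs}
\begin{tabular}{lll}
\toprule
Algorithm & Running Time & Depends on\\
\midrule
Mitchell, Papadimitriou~\cite{MP91} & $O(n^8\log\frac{n\Delta\rho}{\eps})$ & geometry, weights\\[2pt]
Aleksandrov et al.~\cite{AMS05} & $O(\frac{Cn}{\sqrt\eps}\log\frac n\eps\log\frac1\eps)$ & geometry, weights\\[2pt]
Sun, Reif~\cite{SR06} & $O(\frac{C'n}{\eps}\log\frac n\eps\log\frac1\eps)$ & geometry\\[2pt]
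Cheng et al.~\cite{CNVW08} & $O(\frac{\rho\log\rho}{\eps}n^3\log\frac{\rho n}{\eps})$ & weights\\[2pt]
Cheng, Jin, Vigneron~\cite{CJV15} & $O(\frac{n^4}{\eps}\log\frac n\eps\log^2\frac{\rho n}{\eps})$ & weights\\[2pt]
Corollary~\ref{cor:main} & $O(n^{16}\log\frac n\eps)$ & neither\\
\bottomrule
\end{tabular}
\end{table}

\paragraph*{Our Contributions.}
We answer the above question positively, with logarithmic dependence on $1/\eps$. Let $h$ bound the number of segments of a shortest path. We compute
\begin{itemize}
\item an exact shortest path in $O(Knh^4)$ time if the unit ball of the norm is a polygon with $K$ vertices (Theorem~\ref{thm:exact}), and
\item a $(1+\eps)$-approximate shortest path in $O(nh^5\log(h/\eps))$ time for the Euclidean norm (Theorem~\ref{thm:euclid}).
\end{itemize}
We also prove that $h\in O(n^3)$ suffices for every norm (Theorem~\ref{thm:links}). To the best of our knowledge, these are the first strongly polynomial algorithms for either problem. The exponents are large, and the earlier schemes remain faster when the input numbers are moderate.

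Our starting point is the shifting argument that Froese, Jain, Rymar, and Weller~\cite{FJRW19} use for dynamic time warping on run-length encoded time series. If a diagonal piece of a warping path connects two pieces running along block boundaries, then moving it sideways changes the cost linearly. It can therefore be moved until it meets a block corner. We shift a whole refracted polyline in the same way until it meets a vertex (Lemma~\ref{lem:shift}). For Euclidean shortest paths, the resulting statement already appears in~\cite{MP91}. Shifting proves it for every norm and under a bound on the number of segments. It limits how often a path can bounce off an edge, which would otherwise double our set of candidates in every round.

We prune candidates with a variant of the ``one angle, one split'' rule of Chen and Han~\cite{CH96}. Cheng and Jin~\cite{CJ14a,CJ14b} combined this rule with convex programming and with polyhedral distance functions on unweighted surfaces. In their settings, a shortest path visits every face at most once, which fails in the presence of weights.

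\section{Preliminaries}

\paragraph*{Weighted Regions.}
The input consists of $n\ge2$ closed triangles in the plane, called \emph{faces}. Any two faces are disjoint or share exactly a vertex or an edge. Each face $f$ has a weight $w(f)\ge0$, and all points outside the faces are obstacles. We are also given a norm $\|\cdot\|$ and two different vertices $s$ and $t$ in the same connected component. Any polygonal subdivision with two marked points can be brought into this form with linearly many triangles.

An edge is \emph{inner} if it belongs to two faces. A point lies \emph{inside} an edge if it lies in its relative interior.

\begin{definition}
A \emph{path} $P$ consists of \emph{nodes} $p_0,\dots,p_m$ and faces $f_1,\dots,f_m$ with $p_{i-1},p_i\in f_i$. The segment $p_{i-1}p_i$ is \emph{link} $i$, and it \emph{belongs} to $f_i$. The \emph{cost} of $P$ is $\sum_{i=1}^m w(f_i)\|p_i-p_{i-1}\|$.
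\end{definition}

A link along an edge may belong to the lighter of the two faces, as is usual. A link is a \emph{crossing link} if its endpoints lie inside two different edges. It is an \emph{edge link} if they lie inside the same edge.

Let $\OPT_h$ be the least cost of an $s$-$t$ path with at most $h$ links. We always assume $h\ge n$, so such a path exists. The minimum is attained because there are finitely many face sequences and faces are compact. The \emph{distance} between $s$ and $t$ is $\inf_h\OPT_h$.

\begin{definition}
An $s$-$t$ path with at most $h$ links is \emph{$h$-extremal} if it has cost $\OPT_h$, has the fewest links subject to this, and has the most nodes at vertices subject to both.
\end{definition}

\paragraph*{Model of Computation.}
Time is the number of operations on a real RAM. We use additions, subtractions, multiplications, divisions, and comparisons. For the Euclidean norm we also use square roots.

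\section{The Algorithm}\label{sec:algo}

We first describe the shape of extremal paths.

\begin{observation}\label{obs:basic}
Every $h$-extremal path has the following properties.
\begin{enumerate}
\item[(i)] If $p_i$ and $p_j$ with $j\ge i+2$ lie in a common face $g$, then the subpath between them costs less than $w(g)\|p_i-p_j\|$. In particular, one of its links belongs to a face lighter than $g$.
\item[(ii)] The nodes are pairwise different, and non-consecutive links are disjoint.
\item[(iii)] Every node is a vertex or lies inside an inner edge. In the latter case, its two links belong to the two different faces at this edge.
\end{enumerate}
\end{observation}

If (i) or (ii) failed, a shortcut would remove a link without raising the cost. The second sentence of (i) uses the triangle inequality. By (i), consecutive links belong to different faces, which gives (iii).

The next lemma carries the shifting argument of~\cite{FJRW19} over to our setting. Edge links take the place of the pieces along block boundaries, and vertices take the place of block corners.

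\begin{lemma}\label{lem:shift}
Between any two edge links of an $h$-extremal path, there is a node at a vertex.
\end{lemma}

\begin{proof}
Suppose that links $i<j$ are edge links and that none of $p_i,\dots,p_{j-1}$ is a vertex. Choose $j-i$ minimal. Then all links strictly between $i$ and $j$ are crossing links.

Move $p_i$ along its edge by a signed amount $\theta$. Move $p_{i+1},\dots,p_{j-1}$ along their edges so that the crossing links keep their directions. More precisely, let $c$ be the common vertex of the two edges joined by link $k$. If $p_{k-1}$ moves to $c+\lambda(p_{k-1}-c)$, then $p_k$ moves to $c+\lambda(p_k-c)$. By induction, every moved node is an affine function of $\theta$. Links $i$ and $j$ also keep their directions, since each of them stays on the line of its edge. Hence, the vector of each of the links $i,\dots,j$ is its original vector times a factor that is affine in $\theta$.

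Let $I$ be the set of $\theta$ for which all moved nodes stay on their edges and all factors are nonnegative. It is a compact interval with $0$ in its interior. On $I$, the cost is an affine function of $\theta$. It is minimal at $0$ and therefore constant. At an endpoint of $I$, some link has length zero or some moved node is a vertex. In the first case we can delete a link, and in the second case we have more nodes at vertices. Both contradict extremality.
\end{proof}

\paragraph*{Channels.}
The algorithm does not fix the positions of nodes in advance. It only records the edges on which they lie.

A \emph{channel} $\sigma=(v,d;f_1,e_1,\dots,f_m,e_m)$ consists of a vertex $v\in f_1$, the cost $d$ of a stored $s$-$v$ path, and faces and inner edges such that $e_j$ is an edge of $f_j$ and $f_{j+1}$ is the other face at $e_j$. Its \emph{head} is $(e_m,f)$, where $f$ is the face at $e_m$ other than $f_m$. For $x\in e_m$, let
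\[
F_\sigma(x)=d+\min\Big\{\sum_{j=1}^m w(f_j)\|p_j-p_{j-1}\| \;:\; p_0=v,\ p_j\in e_j,\ p_m=x\Big\}.
\]
For a function $F$ on a part of the boundary of a face $f$, and for $x\in f$, we write
\[
\hat F(x)=\min_y\big(F(y)+w(f)\|x-y\|\big).
\]
For $\hat F_\sigma$, the face is always the one in the head of $\sigma$. We \emph{extend} $\sigma$ to an inner edge $e$ of $f$ by appending $f,e$. The function of the new channel is $\hat F_\sigma$ restricted to $e$. The choice $e=e_m$ is allowed and corresponds to an edge link.

Let $C$ be a directed curve. We regard functions as equal to $\infty$ outside their domains. We say that $F$ \emph{precedes} $G$ \emph{along} $C$ if
\[
F(y)+G(y')\le F(y')+G(y)\qquad\text{whenever $y$ comes before $y'$ on $C$.}
\]
Reversing $C$ reverses this relation. If no point in the domain of $F$ comes after a point in the domain of $G$, then $F$ precedes $G$.

\begin{lemma}\label{lem:order}
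Let $f$ be a face with vertices $a,b,c$. Let one of $C$ and $C'$ be the edge from $a$ to $b$, and let the other be either the same edge or the boundary curve $a\to c\to b$. If $F$ precedes $G$ along $C$, then $\hat F$ precedes $\hat G$ along $C'$.
\end{lemma}

\begin{proof}
Write $w=w(f)$, and let $x$ come before $x'$ on $C'$. Let $y$ attain $\hat G(x)$ and let $y'$ attain $\hat F(x')$. If $y$ comes before $y'$, then
\[
\hat F(x)+\hat G(x')\le F(y)+G(y')+w\|x-y\|+w\|x'-y'\|\le \hat F(x')+\hat G(x).
\]
Otherwise, the segments $y'x'$ and $yx$ intersect. The triangle inequality at a common point gives $\|x-y'\|+\|x'-y\|\le\|x'-y'\|+\|x-y\|$. Hence,
\[
\hat F(x)+\hat G(x')\le F(y')+G(y)+w\|x-y'\|+w\|x'-y\|\le \hat F(x')+\hat G(x).\qedhere
\]
\end{proof}

\paragraph*{Rounds.}
Algorithm~\ref{alg:main} adds one link per round. After round $i$, it holds a value $D_i(v)$ for each vertex $v$. If this value is finite, then it is the cost of a stored $s$-$v$ path with at most $i$ links.

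The algorithm also holds channels, each with a \emph{tag}. The tag is the round in which the channel took an edge link, or $0$ if it has taken none. By Lemma~\ref{lem:shift}, no channel needs a second edge link. Channels with the same round, head, and tag form a \emph{list}. A list with head $(ab,f)$ is \emph{sorted from $a$ to $b$} if $F_\sigma$ precedes $F_\tau$ along the edge from $a$ to $b$ whenever $\sigma$ stands before $\tau$.

\begin{algorithm}[t]
\caption{Cheapest path with at most $h$ links. Extensions to edges that are not inner are skipped.}\label{alg:main}
\DontPrintSemicolon
$D_0(s):=0$ and $D_0(v):=\infty$ for $v\ne s$; round $0$ has no channels\;
\For{$i=1,\dots,h$}{
  $D_i:=D_{i-1}$\;
  \ForEach{face $f$ and vertex $v$ of $f$ with $D_{i-1}(v)<\infty$}{
    \lForEach{vertex $u$ of $f$}{$D_i(u):=\min\{D_i(u),\,D_{i-1}(v)+w(f)\|u-v\|\}$\label{ln:vv}}
    \lForEach{inner edge $e$ of $f$}{start the channel $(v,D_{i-1}(v);f,e)$ with tag $0$\label{ln:start}}
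  }
  \ForEach{nonempty list $\Lambda$ of round $i-1$}{
    let $\Lambda$ have head $(ab,f)$ and tag $r$, and let it be sorted from $a$ to $b$\;
    let $c$ be the third vertex of $f$\;
    \lForEach{$\sigma\in\Lambda$ and $u\in\{a,b,c\}$}{$D_i(u):=\min\{D_i(u),\Eval(\sigma,u)\}$\label{ln:eval}}
    $\pi:=\Pivot(\Lambda)$\;
    extend $\pi$ and all channels before it to $ac$, with tag $r$\label{ln:left}\;
    extend $\pi$ and all channels after it to $cb$, with tag $r$\label{ln:right}\;
    \lIf{$r=0$}{extend all channels of $\Lambda$ to $ab$, with tag $i$\label{ln:turn}}
  }
  collect the new channels in sorted lists\label{ln:sort}\;
}
\Return{the path stored with $D_h(t)$}
\end{algorithm}

There are two subroutines. The call $\Eval(\sigma,x)$ finds a path that follows $\sigma$ and continues with one link to $x$, and it returns the cost of this path. The call $\Pivot(\Lambda)$ selects a channel $\pi\in\Lambda$. We call the subroutines \emph{$(U,\eta)$-accurate} if the following holds, in the notation of Algorithm~\ref{alg:main}, for all $\sigma\in\Lambda$ and all $x\in f$ with $\hat F_\sigma(x)\le U$.
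\begin{enumerate}
\item[(E)] If $x$ is a vertex, then $\Eval(\sigma,x)\le\hat F_\sigma(x)+\eta$.
\item[(P)] If $\sigma$ stands before $\pi$ and $x\in cb$, or if $\sigma$ stands after $\pi$ and $x\in ac$, then $\hat F_\pi(x)\le\hat F_\sigma(x)+\eta$.
\end{enumerate}

\begin{lemma}\label{lem:main}
Algorithm~\ref{alg:main} creates $O(nh^3)$ channels, and Line~\ref{ln:sort} takes constant time per channel. If the subroutines are $(U,\eta)$-accurate and $\OPT_h+h\eta\le U$, then $D_h(t)\le\OPT_h+h\eta$.
\end{lemma}

\begin{proof}
We first sort the new lists. Consider the channels of round $i$ with a fixed tag that leave a face with vertices $a,b,c$ through the edge $ab$. If the tag is $i$, then they all come from one list at $ab$. They keep their order by Lemma~\ref{lem:order}. Otherwise, we concatenate the following groups, some of which may be empty:
\begin{itemize}
\item the channel started at $a$,
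\item the channels coming from $ac$, sorted from $a$ to $c$,
\item the channel started at $c$,
\item the channels coming from $cb$, sorted from $c$ to $b$,
\item the channel started at $b$.
\end{itemize}
Regard a channel started at $v$ as arising from the function with domain $\{v\}$ and value $D_{i-1}(v)$. Then the functions before the extension precede one another along $a\to c\to b$ in the listed order. By Lemma~\ref{lem:order}, the new list is sorted from $a$ to $b$.

Next, we count the channels. For each tag and round, there are at most $3n$ lists. Lines~\ref{ln:left} and~\ref{ln:right} duplicate only one channel per list, and Line~\ref{ln:start} adds at most $9n$ channels per round. Hence, every round has $O(nh)$ channels with tag $0$. Tag $r>0$ begins in round $r$ with $O(nh)$ channels and gains at most $3n$ per round. Summing over all tags and rounds gives $O(nh^3)$.

For the cost bound, let $p_0,\dots,p_m$ be an $h$-extremal path with faces $f_1,\dots,f_m$. Let $\gamma_i$ be the cost of its first $i$ links. If $p_i$ is not a vertex, consider the links between the last earlier node at a vertex and $p_i$. By Lemma~\ref{lem:shift}, at most one of them is an edge link. Let $r_i$ be its index, or $0$ if there is none. We prove the following by induction on $i$.
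\begin{itemize}
\item If $p_i$ is a vertex, then $D_i(p_i)\le\gamma_i+i\eta$.
\item If $p_i$ lies inside an edge $e$, then round $i$ has a channel $\sigma$ with head $(e,f_{i+1})$ and tag $r_i$ such that $F_\sigma(p_i)\le\gamma_i+i\eta$.
\end{itemize}
This holds for $i=0$. If $p_{i-1}$ is a vertex, then the claim for $i$ follows from Line~\ref{ln:vv} or Line~\ref{ln:start}. The head is correct by Observation~\ref{obs:basic}(iii).

Otherwise, let $\sigma$ be the channel given for $p_{i-1}$. Then $\hat F_\sigma(p_i)\le\gamma_i+(i-1)\eta\le U$. If $p_i$ is a vertex, we use Line~\ref{ln:eval} and (E). If link $i$ is an edge link, then $r_{i-1}=0$, and Line~\ref{ln:turn} creates the required channel. If link $i$ is a crossing link, then either $\sigma$ itself is extended to the edge of $p_i$, or the pivot is extended to it and satisfies (P). The pivot has the same tag as $\sigma$, so the claim holds in both cases.

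Finally, $D_h(t)\le D_m(t)\le\OPT_h+h\eta$.
\end{proof}

\paragraph*{Polygonal Norms.}
For a polygonal norm, the functions of channels can be stored explicitly.

\begin{lemma}\label{lem:poly}
Let the unit ball have $K$ vertices, and let $\sigma$ be a channel with $m$ faces. Then $F_\sigma$ is convex and piecewise linear with at most $Km$ pieces. Given $F_\sigma$, the restriction of $\hat F_\sigma$ to any edge of the face in its head can be computed in $O(Km)$ time.
\end{lemma}

\begin{proof}
For $m=1$, the function $F_\sigma$ is a maximum of $K$ affine functions. Now let $F=F_\sigma$ have $M$ pieces, and let $(e,f)$ be the head. Choose affine coordinates in which $e$ lies on the first axis and $f$ lies in the upper half-plane. We have $w(f)\|z\|=\max_{\xi\in Z}\langle\xi,z\rangle$ for a convex polygon $Z$ with at most $K$ vertices. By the minimax theorem,
\[
\hat F(x)=\max_{\xi\in Z}\big(\langle\xi,x\rangle-F^*(\xi_1)\big),\qquad\text{where } F^*(\xi_1)=\max_{y\in e}\big(\xi_1y_1-F(y)\big).
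\]
The function $F^*$ is piecewise linear, and its breakpoints are the slopes of $F$. Since $x_2\ge0$, the maximum over $Z$ is attained on the upper boundary of $Z$. There, it is attained at a vertex of $Z$ or at a point whose first coordinate is a slope of $F$. These at most $M+K$ points do not depend on $x$. Thus, $\hat F$ is a maximum of at most $M+K$ affine functions, which proves the bound on the pieces by induction.

We obtain these affine functions by merging two sorted lists. Restricted to an edge, their slopes are the values of a linear function along a convex chain, so they form at most two monotone sequences. Their upper envelope can therefore be computed in linear time.
\end{proof}

By tracing minimizers backwards through the stored functions, we find a path of cost $\hat F_\sigma(x)$ in $O(Km^2)$ time.

\begin{theorem}\label{thm:exact}
If the unit ball has $K$ vertices, then a path of cost $\OPT_h$ with at most $h$ links can be computed in $O(Knh^4)$ time.
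\end{theorem}

\begin{proof}
We store $F_\sigma$ with each channel, so $\Eval$ is exact. As pivot, we choose a channel $\pi$ that minimizes $\hat F_\pi(c)$. Let $\sigma$ stand before $\pi$, and let $x\in cb$. Lemma~\ref{lem:order} yields
\[
\hat F_\sigma(c)+\hat F_\pi(x)\le\hat F_\sigma(x)+\hat F_\pi(c),
\]
and hence $\hat F_\pi(x)\le\hat F_\sigma(x)$. The other case of (P) is symmetric. So the subroutines are $(\infty,0)$-accurate, and Lemma~\ref{lem:main} applies. Each channel takes $O(Kh)$ time by Lemma~\ref{lem:poly}. Paths are kept as pointers to channels, and only the final one is traced back.
\end{proof}

\paragraph*{The Euclidean Norm.}
Here, evaluating a channel is a convex program. We use the following form of the barrier method~\cite[Theorem~2.4.1]{Ren01}.

\begin{quote}
Let $X$ be a bounded open convex set with a self-concordant barrier of parameter $\nu$. Let $x'\in X$ and $0<\lambda\le1$ satisfy $x'+\lambda(x'-x)\in X$ for all $x\in X$, and let $0<\delta'<1$. For any linear objective, $O(\sqrt\nu\log\frac{\nu}{\lambda\delta'})$ Newton steps starting from $x'$ yield a point of $X$ whose value is at most $\inf+\,\delta'(\sup-\inf)$.
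\end{quote}

For a bound independent of the input numbers, we need a domain of the right scale and a well-centered starting point. We obtain both from the $L_1$ norm.

\begin{lemma}\label{lem:convex}
For the Euclidean norm, let $\sigma$ be a channel with $m-1$ faces, let $x$ be a point of the face in its head, and let $0<\delta<1$. A path that follows $\sigma$ to $x$ and costs at most $(1+\delta)\hat F_\sigma(x)$ can be computed in $O(m^2\log(m/\delta))$ time.
\end{lemma}

\begin{proof}
Describe the nodes on the edges of $\sigma$ by parameters $u\in[0,1]^{m-1}$. The weighted link vectors $\phi_i(u)=w(f_i)(p_i-p_{i-1})$ for $i=1,\dots,m$ are affine in $u$, and $\phi_i$ depends only on $u_{i-1}$ and $u_i$. It suffices to approximate $\Phi=\min_u\sum_i\|\phi_i(u)\|_2$.

By Lemma~\ref{lem:poly}, we can compute a minimizer $u^\circ$ of $\sum_i\|\phi_i(u)\|_1$ and its value $V$ in $O(m^2)$ time. Then $V/\sqrt2\le\Phi\le V$. If $V=0$, we are done. Otherwise, we minimize $\sum_i\ell_i$ over
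\[
X=\{(u,\ell): 0<u_i<1 \text{ and } \|\phi_i(u)\|_2<\ell_i<4V \text{ for all } i\}.
\]
The infimum is $\Phi$, and the supremum is at most $4mV$. The standard barrier for $X$ is the sum of the terms $-\log u_i$, $-\log(1-u_i)$, $-\log(\ell_i^2-\|\phi_i(u)\|_2^2)$, and $-\log(4V-\ell_i)$. Its parameter is at most $5m$. Its Hessian is banded, so a Newton step takes $O(m)$ time.

To find a starting point, consider the polytope
\[
R=\{u\in[0,1]^{m-1}:\|\phi_i(u)\|_\infty\le4V\text{ for all }i\}.
\]
It contains the projection of $X$ and a neighborhood of $u^\circ$ in the cube. Its constraints couple only consecutive coordinates. One forward and one backward pass over intervals therefore give the range of every coordinate on $R$. Any value in this range can be completed to a point of $R$ in $O(m)$ time.

For each $i$, take one point of $R$ that minimizes $u_i$ and one that maximizes $u_i$. Let $\bar u$ be the average of these $2(m-1)$ points. Set
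\[
u'=\tfrac78u^\circ+\tfrac18\bar u,\qquad \ell'_i=3V,\qquad\lambda=\tfrac1{16m}.
\]
For all $u\in R$, we have $u'_i\ge\lambda u_i$ and $1-u'_i\ge\lambda(1-u_i)$. In particular, $0<u'_i<1$. Moreover, $\|\phi_i(u')\|_2\le\frac78V+\frac18\cdot4\sqrt2V<2V$. Hence, $(u',\ell')\in X$.

Now let $(u,\ell)\in X$ and $(u'',\ell'')=(1+\lambda)(u',\ell')-\lambda(u,\ell)$. The above inequalities give $0<u''_i<1$, and
\[
\|\phi_i(u'')\|_2\le2V+6\lambda V<3V-\lambda V\le\ell''_i\le3V+3\lambda V<4V.
\]
Thus, $(u'',\ell'')\in X$. The barrier method with $\delta'=\delta/(6m)$ takes $O(\sqrt m\log(m/\delta))$ steps, and its error is at most $\frac23\delta V\le\delta\Phi$.
\end{proof}

One difficulty remains. The vertex $c$ may be so far away that a small relative error at $c$ exceeds $\OPT_h$. We therefore compare the channels at the last point that is still cheap to reach.

\begin{theorem}\label{thm:euclid}
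For the Euclidean norm and $0<\eps\le1$, a path of cost at most $(1+\eps)\OPT_h$ with at most $h$ links can be computed in $O(nh^5\log(h/\eps))$ time.
\end{theorem}

\begin{proof}
We first apply Theorem~\ref{thm:exact} to the $L_1$ norm. The resulting value $L$ satisfies $\OPT_h\le L\le\sqrt2\,\OPT_h$. If $L=0$, we return the path found. Otherwise, we set
\[
U=2L,\qquad\delta=\frac{\eps}{6h},\qquad\eta=2\delta U.
\]
Then $h\eta\le\eps\OPT_h$ and $\OPT_h+h\eta\le U$. We implement $\Eval$ by Lemma~\ref{lem:convex}, which gives (E).

With each channel $\sigma$, we also store the function $G_\sigma$ that is defined like $F_\sigma$, with the same $d$, but with $L_1$ lengths. Then $\hat F_\sigma\le\hat G_\sigma\le\sqrt2\hat F_\sigma$, where $\hat G_\sigma$ uses the $L_1$ norm as well.

To choose the pivot of $\Lambda$, let $z$ be the point of $ac$ closest to $c$ such that $\hat G_\sigma(z)\le2U$ for some $\sigma\in\Lambda$. If there is no such point, then $\hat F_\sigma>U$ on $ac$ for all $\sigma\in\Lambda$. In this case, the first channel of $\Lambda$ satisfies (P) vacuously.

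Otherwise, let $\pi$ minimize $\Eval(\pi,z)$. Since $\min_\sigma\hat F_\sigma(z)\le2U$, we have
\begin{equation}\label{eq:pivot}
\hat F_\pi(z)\le\hat F_\sigma(z)+\eta\qquad\text{for all }\sigma\in\Lambda.
\end{equation}
Let $\sigma$ and $x$ be as in (P). If $\sigma$ stands before $\pi$ and $x\in cb$, then $x$ does not come before $z$ on $a\to c\to b$. If $\sigma$ stands after $\pi$ and $x\in ac$, then $\hat G_\sigma(x)\le\sqrt2U\le2U$, so $x$ does not come after $z$. In both cases, Lemma~\ref{lem:order} gives
\[
\hat F_\pi(x)+\hat F_\sigma(z)\le\hat F_\sigma(x)+\hat F_\pi(z).
\]
Together with~\eqref{eq:pivot}, this proves (P). Lemma~\ref{lem:main} now yields the cost bound.

Each of the $O(nh^3)$ channels needs at most four calls of $\Eval$, plus $O(h)$ time for $G_\sigma$ and for its part in finding $z$.
\end{proof}

\section{The Number of Links}\label{sec:links}

It remains to bound $h$. For Euclidean lengths, Mitchell and Papadimitriou~\cite{MP91} give a quadratic bound on the number of edge crossings. We prove a cubic bound that holds for every norm. The proof follows parallel strands of the path through the faces, a standard device for normal curves (see, e.g.,~\cite{EN13}).

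Let $P$ be an $h$-extremal path for an arbitrary $h$. By Observation~\ref{obs:basic}(ii) and Lemma~\ref{lem:shift}, it has at most $3n$ nodes at vertices and at most $3n$ edge links. Hence, all but $O(n)$ of its links are crossing links.

Let $Q$ be a subpath of $P$. A node of $Q$ is \emph{regular} if it is incident to two crossing links of $Q$, and \emph{special} otherwise. There are $O(n)$ special nodes.

A \emph{gap} of $Q$ consists of two nodes $x,x'$ of $Q$ inside the same edge $e$, with no node of $Q$ between them, together with one of the two faces $f$ at $e$. Suppose that
\begin{enumerate}
\item[(a)] $x$ and $x'$ are regular,
\item[(b)] their links in $f$ end inside the same edge $e'$, at nodes $y$ and $y'$, and
\item[(c)] no node of $Q$ lies between $y$ and $y'$.
\end{enumerate}
Then $y$, $y'$, and the other face at $e'$ form the \emph{successor} of the gap.

By Observation~\ref{obs:basic}(iii), a gap is the successor of at most one gap. Moreover, when we repeatedly take successors, each of the two nodes travels along $Q$ in a fixed direction, so there are no cycles. The gaps thus split into maximal sequences of successors, which we call \emph{bands}.

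\begin{lemma}\label{lem:bands}
There is a number $N\in O(n)$ such that every subpath $Q$ has at most $N$ bands.
\end{lemma}

\begin{proof}
We count the gaps without a successor. Each special node lies in at most four gaps, so (a) fails for $O(n)$ gaps.

The crossing links in a face $f$ with vertices $a,b,c$ are pairwise disjoint. Along $ab$, those that lead to $ac$ therefore come before those that lead to $cb$. Hence, among the gaps satisfying (a), condition (b) fails at most once for each face and each of its edges.

Now suppose that (a) and (b) hold. A crossing link of $Q$ in $f$ with one end strictly between $y$ and $y'$ would have its other end strictly between $x$ and $x'$, which is impossible. This has two consequences: every node between $y$ and $y'$ is special, and different gaps with the same face $f$ yield disjoint open intervals $yy'$. So each special node makes (c) fail for at most two gaps.
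\end{proof}

\begin{lemma}\label{lem:mono}
Let $S$ be a segment inside an edge. If a subpath $Q$ visits its nodes in $S$ in the order in which they lie on $S$, then there are at most $N+1$ such nodes.
\end{lemma}

\begin{proof}
Let $p_\alpha$ and $p_\beta$ with $\alpha<\beta$ be consecutive nodes of $Q$ in $S$. Consider the gap that they form with the face $f_{\alpha+1}$. We claim that its band continues for fewer than $\beta-\alpha$ further steps.

If $p_\beta$ travels backwards along $Q$, then the gap after $k$ steps has the nodes $p_{\alpha+k}$ and $p_{\beta-k}$. For $k=\lfloor(\beta-\alpha)/2\rfloor$, these nodes coincide or are joined by an edge link. So the band has ended by then.

If $p_\beta$ travels forwards for $\beta-\alpha$ steps, then $f_{\alpha+k}=f_{\beta+k}$ for $k=1,\dots,\beta-\alpha$. Let $g=f_{\alpha+k}$ be a lightest one of these faces. The nodes $p_{\alpha+k-1}$ and $p_{\beta+k}$ lie in $g$, and no link between them belongs to a lighter face. This contradicts Observation~\ref{obs:basic}(i) and proves the claim.

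None of the nodes $p_{\alpha+1},\dots,p_{\beta-1}$ lies in $S$. Hence, the band contains no later gap with both nodes in $S$. Different consecutive pairs in $S$ therefore lie in different bands, and Lemma~\ref{lem:bands} completes the proof.
\end{proof}

\begin{theorem}\label{thm:links}
For every norm and every $h$, an $h$-extremal path has $O(n^3)$ links.
\end{theorem}

\begin{proof}
We show that at most $4(N+1)^2$ nodes of $P$ lie inside any edge $e$. Fix a face $f$ at $e$, and consider the gaps of $P$ on $e$ with face $f$. Such a gap \emph{returns} if a later gap of its band lies on $e$. The gaps that do not return lie in different bands, so there are at most $N$ of them. They cut the nodes inside $e$ into at most $N+1$ groups of consecutive nodes. It suffices to show that each group has at most $4(N+1)$ nodes.

Let $x_1,\dots,x_q$ with $q\ge2$ be a group, in the order along $e$. Let $A_j$ be the subpath that starts at $x_j$, enters $f$, and ends at its first return to $e$. It may run forwards or backwards along $P$. Since all gaps in the group return, the arcs $A_j$ consist of crossing links and pass through the same sequence of edges and faces. After any number of steps, they are at $q$ different nodes.

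The arcs are different subpaths of $P$. Otherwise, one subpath would be traversed from both ends, and its two traversals would reach a common node or the ends of an edge link in the middle. Consequently, two arcs can meet only in their endpoints.

\emph{The arcs are nested.}
For $1<j<q$, let $C_j$ be the simple polygon formed by $A_j$ and the part of $e$ between its endpoints. Two neighboring arcs bound a strip, which is made of one quadrilateral for each pair of corresponding links. The open strip does not meet $e$. It does not meet $A_j$ either, since a crossing link that enters one of the quadrilaterals would have a node strictly between the two nodes of a gap.

The open strips and the arcs without their endpoints that lie between $A_1$ and $A_j$, including $A_1$ and excluding $A_j$, form a connected set that avoids $C_j$. The same is true between $A_j$ and $A_q$. These two sets touch the first link of $A_j$ from opposite sides. By the Jordan curve theorem, one of them lies inside $C_j$, and hence in the convex hull of $A_j$.

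Call $j$ \emph{low} if the convex hull of $A_j$ contains all $A_i$ with $i<j$, and \emph{high} if it contains all $A_i$ with $i>j$. We have shown that every index is low or high; for $j=1$ and $j=q$ this is trivial. If $i<j$ with $i$ high and $j$ low, then $A_i$ and $A_j$ have the same convex hull. This hull has an extreme point off the line through $e$, which would be a common node of both arcs. As this is impossible, there is an index $j_0$ such that $1,\dots,j_0$ are low and $j_0+1,\dots,q$ are high. By symmetry, it suffices to show that $j_0\le2(N+1)$.

\emph{Nested arcs are visited in order.}
Let $i,k<j\le j_0$, and suppose that $P$ visits $x_j$ between $x_i$ and $x_k$. The arcs are different subpaths between consecutive visits to $e$, so $P$ also traverses $A_j$ between $A_i$ and $A_k$. Let $g$ be a lightest face in their common face sequence. Choose nodes $p$ of $A_i$ and $p'$ of $A_k$ that lie in $g$. Both lie in the convex hull of $A_j$, so $\|p-p'\|$ is at most the length of $A_j$. The subpath between $p$ and $p'$ contains $A_j$. It therefore has at least two links and costs at least $w(g)\|p-p'\|$. This contradicts Observation~\ref{obs:basic}(i).

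Thus, every $x_j$ with $j\le j_0$ is visited either before all of $x_1,\dots,x_{j-1}$ or after all of them. Split $P$ at $x_1$. Each of the two parts visits its nodes in the segment $x_1x_{j_0}$ in the order in which they lie on this segment, in one direction or the other. Lemma~\ref{lem:mono} gives $j_0\le2(N+1)$.
\end{proof}

By Theorem~\ref{thm:links}, $\OPT_h$ stops decreasing at some $h\in O(n^3)$. So a shortest path exists, and Theorems~\ref{thm:exact} and~\ref{thm:euclid} yield our main result.

\begin{corollary}\label{cor:main}
Consider $n$ triangles with arbitrary coordinates and arbitrary nonnegative weights.
\begin{enumerate}
\item[(i)] If the unit ball is a polygon with $K$ vertices, then an exact shortest path can be computed in $O(Kn^{13})$ time.
\item[(ii)] For the Euclidean norm and $0<\eps\le1$, a $(1+\eps)$-approximate shortest path can be computed in $O(n^{16}\log(n/\eps))$ time.
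\end{enumerate}
\end{corollary}

Any smaller bound on the number of links can be substituted directly. For example, $h\in O(n^2)$ turns the running time in (ii) into $O(n^{11}\log(n/\eps))$.

\section{Conclusion}

We showed that the number of operations needed for the weighted region problem does not have to depend on the geometry or on the weights. Polygonal norms admit an exact algorithm, and the Euclidean norm admits an approximation scheme with logarithmic dependence on the accuracy.

The most obvious task is to lower the exponents. Our algorithm never compares channels from different rounds or with different tags, and such comparisons might remove most of them. A second question concerns anisotropic regions~\cite{CNVW08}, where every face has its own norm. The proof of Theorem~\ref{thm:exact} compares lengths only within single faces, so it covers polygonal norms that vary from face to face. Theorem~\ref{thm:links}, however, needs a common norm. Can the anisotropic problem be approximated in strongly polynomial time by treating long spirals implicitly?

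\end{document}
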